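\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,natbib}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}
\renewcommand{\thelem}{S\arabic{lem}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\g}{\,\vert\,}
\newcommand{\adw}{\operatorname{adw}}
\newcommand{\subw}{\operatorname{subw}}
\newcommand{\ssubw}{\#\!\operatorname{subw}}
\newcommand{\nb}{\operatorname{ne}}

\title{Mixture-based exact inference and counting\\ under bounded submodular width}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Summing a product of tables is the basic operation of exact inference in graphical models, of counting constraint satisfaction and of database aggregation. For sparse tables of unbounded arity, deciding whether the product has a nonzero entry is fixed-parameter tractable when the scopes have bounded submodular width. Whether the sum itself is then tractable has remained open, because the known decision algorithms cover the support by overlapping pieces. In this paper we give a positive answer by representing the product as a mixture of decomposable models with disjoint supports, each having its own graph. For a hypergraph $H$ of submodular width $w$ and tables with at most $N$ nonzero entries, the sum can be computed in $f(H)N^{O(w\sqrt{\log 2w})}$ operations over any commutative semiring. Under the Exponential Time Hypothesis, no class of unbounded width admits an exponent $o(w/\log w)$, even for the decision problem; the earlier bound was $o(w^{1/4})$. Together, these results characterize the classes of hypergraphs on which exact inference and counting are fixed-parameter tractable.

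\vspace{0.4cm}
\noindent
Keywords: counting constraint satisfaction; decomposable graph; exact inference; mixture model; submodular width.
\end{abstract}

\section{Introduction}

Many computations in statistics, artificial intelligence and data management reduce to summing a product of tables over all configurations of some categorical variables. Examples are the normalizing constant of a graphical model, the number of solutions of a constraint satisfaction problem, and the size of a database join. Here we consider tables of any arity, each stored as a list of at most $N$ nonzero entries, whose scopes form a hypergraph $H$. We ask for which classes of hypergraphs the sum is \emph{fixed-parameter tractable}, that is, computable in time $f(H)N^{O(1)}$.

Existing algorithms use either one decomposition of $H$ or several. The junction tree algorithm \citep{LS88} is of the first kind. For bounded arity it is tractable under bounded treewidth, and this condition is necessary under a standard complexity assumption \citep{DJ04}. For unbounded arity, one decomposition suffices under bounded fractional hypertree width \citep{GM14,ANR16}. Algorithms of the second kind go further. \citet{Marx13} proved that \emph{deciding} whether the product has a nonzero entry is tractable under bounded submodular width, a strictly weaker requirement \citep{Marx11}. He also showed that, assuming the Exponential Time Hypothesis (ETH), no class of unbounded width $w$ admits an exponent $o(w^{1/4})$. His algorithm and its refinement by \citet{ANS17} cover the support by pieces that may overlap, and so they do not yield the sum.

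The exact counting problem has therefore stayed open between fractional hypertree width and submodular width; see \citet{BLR23}. Approximate counting is tractable in this range \citep{FGRZ22}, and the support has small factorised representations \citep{BV25}. For exact counting, \citet{FAQAI} gave an algorithm whose exponent is a larger parameter, the sharp submodular width. To our knowledge, this parameter was not known to be bounded by any function of the submodular width.

We close the gap using a construction that resembles the model of \citet{FC26}. Those authors cluster categorical data through a mixture in which every cluster has its own decomposable graph, and they allocate observations by predictive probabilities computed from table counts. We use such a mixture as an exact computational representation, and no prior is involved. Configurations are allocated to clusters according to predictive probabilities read from the input tables, one table at a time. This makes the clusters disjoint and introduces no new scope. Our main result is that every cluster then has a decomposable graph with small clique tables. The exponent is $O(w\sqrt{\log 2w})$, and we complement it with a lower bound of order $w/\log w$.

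Several ingredients are due to others. Splitting tables by degrees goes back to \citet{AYZ97}, and algorithms close to ours appear in \citet{JR18} and \citet{FAQAI}; what is new is the bound on their exponent. The order-dependent cost of a set, the rounding in Lemma~\ref{lem:line} and the recursion built on it are adapted from Section~5 of \citet{Marx13}, where they are applied to submodular functions. We show that they need only information internal to single tables. We then combine them with ball growing \citep{LR99} and the structure theorem of \citet{ARV09}, in the manner of work on vertex separators \citep{FHL08}. A covering argument makes the loss depend on the width and not on the size of $H$. The lower bound follows the flow embedding method of \citet{Marx10}. Flows were also related to submodular width by \citet{Lan26}.

Section~\ref{sec:back} fixes notation for tables, decomposable graphs and widths. Section~\ref{sec:mix} constructs the mixture, first its clusters and then its graphs. The inference algorithm is given in Section~\ref{sec:inf}. Section~\ref{sec:comp} compares the widths and derives the lower bound and the dichotomy, while Section~\ref{sec:conc} lists what remains open. All proofs are in the Supplementary Material that follows the references.

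\section{Background}\label{sec:back}

We first describe the input, and then the parameters that measure its complexity. Logarithms are in base $2$ unless a base is shown, and $f$ denotes a computable function that may change from line to line.

\subsection{Products of categorical tables}

Let $X_1,\dots,X_q$ be categorical variables with finite sets of levels $\X_1,\dots,\X_q$, and put $V=\{1,\dots,q\}$. For $S\subseteq V$, write $\X_S=\times_{j\in S}\X_j$, and let $x_S$ be the restriction of a configuration $x$ to $S$. Let $H=(V,E)$ be a hypergraph whose edges, called \emph{scopes}, are nonempty and cover $V$. Each scope $e$ carries a table $\psi_e$ on $\X_e$ with values in a commutative semiring. The table is given by the set $R_e$ of rows at which it is nonzero, together with its values there. We set $N=\max\{2,\max_e|R_e|\}$ and wish to compute
\[
Z=\sum_{x\in\X_V}\ \prod_{e\in E}\psi_e(x_e).
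\]
With integer tables taking values $0$ and $1$, $Z$ is the number of solutions of the constraints $x_e\in R_e$. With nonnegative real tables and $Z>0$, it normalizes the distribution $p(x)=Z^{-1}\prod_e\psi_e(x_e)$. For $S\subseteq e$ we use the marginal counts
\[
n^e_{x_S}=\big|\{r\in R_e: r_S=x_S\}\big|.
\]

\subsection{Decomposable graphs and widths}

The \emph{interaction graph} $\G_H$ joins two distinct variables when they share a scope. We write $\nb(v)$ for the neighbours of $v$ in $\G_H$. Paths and components always refer to this graph, and a single vertex counts as a path. An induced path meets each scope in at most two vertices.

A \emph{cover} of $H$ is a decomposable (chordal) graph on $V$ that contains $\G_H$. Its cliques can be arranged in a junction tree \citep{Lau96}. Conversely, completing the bags of a tree decomposition of $\G_H$ gives a cover in which every clique lies in a bag.

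One cover may be wasteful. Let $H$ be the cycle $1-2-3-4-1$. Form the tables as the union of two instances on disjoint levels. In the first, $x_1$ and $x_3$ range freely over $M$ levels while $x_2$ and $x_4$ are constant; in the second, the roles are exchanged. Every cover contains a chord, and so has a clique table with at least $M^2$ nonzero entries. If each instance receives its own chord, all clique tables have $M$ entries.

Let $h$ be a nondecreasing set function on $V$ with $h(\emptyset)=0$ and $h(e)\le1$ for all $e\in E$. Its \emph{width} is the minimum, over covers, of the largest value of $h$ on a clique. Taking the supremum of this width over three families of functions gives:
\begin{itemize}
\item the \emph{adaptive width} $\adw(H)$, for additive $h$ \citep{Marx11};
\item the \emph{submodular width} $\subw(H)$, for $h$ satisfying $h(A\cup B)+h(A\cap B)\le h(A)+h(B)$ for all $A,B$ \citep{Marx13};
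\item the \emph{sharp submodular width} $\ssubw(H)$, for $h$ satisfying that inequality whenever $A\cap B$ lies in a scope \citep{FAQAI}.
\end{itemize}
Thus $1\le\adw\le\subw\le\ssubw$. The additive functions above are the \emph{fractional independent sets}, namely the weights $y\ge0$ on $V$ with $y(e)=\sum_{v\in e}y(v)\le1$ for all $e\in E$.

Finally, the \emph{flow number} $\phi(H)\ge1$ is defined by
\begin{equation}\label{eq:phi}
\frac1{\phi(H)}=\min\ \max_{e\in E}\ \Pr(P\cap e\ne\emptyset),
\end{equation}
where the minimum is over all laws of a random path $P$ whose two endpoints are independent and identically distributed.

\section{Mixtures of decomposable models}\label{sec:mix}

Our representation has the form
\begin{equation}\label{eq:mix}
\prod_{e\in E}\psi_e(x_e)=\sum_{k=1}^K\ \prod_{e\in E}\psi^{(k)}_e(x_e),
\end{equation}
where at most one summand is nonzero at any $x$, and the $k$-th summand is handled with its own cover $\G_k$. The next two subsections construct the clusters and the covers.

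\subsection{Cluster allocation}

Let $b=\lceil N^{1/q}\rceil$, so that $N\le b^q\le2^qN$. For a row $r\in R_e$, a variable $v\in e$ and a set $S\subseteq e\setminus\{v\}$, define
\[
\sigma_e(r;v,S)=\Big\lfloor\log_b\frac{n^e_{r_S}}{n^e_{r_{S\cup\{v\}}}}\Big\rfloor\in\{0,\dots,q\}.
\]
This is a rounded negative logarithm of the predictive probability of $r_v$ given $r_S$, when a row is drawn uniformly from $R_e$. The collection of these numbers over all $(v,S)$ is the \emph{signature} of $r$.

A \emph{cluster} $k$ is a choice, for every scope $e$, of a signature $\sigma_e^{(k)}$ that occurs in $R_e$. Let $R_e^{(k)}$ be the set of rows with that signature, and let $\psi_e^{(k)}$ equal $\psi_e$ on $R_e^{(k)}$ and zero elsewhere. Then \eqref{eq:mix} holds, and $K\le(q+1)^{|E|q2^q}$ whatever the value of $N$. We say that $x$ \emph{belongs} to cluster $k$ if $x_e\in R_e^{(k)}$ for all $e$.

Call a function $c(v\g U)\ge0$, defined for $U\subseteq V$ and $v\notin U$, a \emph{cost} on $H$ if it has the following properties.
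\begin{itemize}
\item[(C1)] $c(v\g U)\le c(v\g U')$ whenever $U'\cap\nb(v)\subseteq U$.
\item[(C2)] $\sum_{i=1}^m c(v_i\g\{v_1,\dots,v_{i-1}\})\le1$ whenever $v_1,\dots,v_m$ are distinct members of one scope.
\end{itemize}
For $U\subseteq V$, let $\bar c(U)$ be the minimum of $\sum_i c(v_i\g\{v_1,\dots,v_{i-1}\})$ over all orderings $v_1,v_2,\dots$ of $U$. To cluster $k$ we attach
\begin{equation}\label{eq:cost}
c_k(v\g U)=\frac1q\min\big\{\sigma^{(k)}_e(v,S): e\ni v,\ S\subseteq U\cap e\big\}.
\end{equation}

\begin{prop}[Marginal tables within a cluster]\label{prop:list}
The function $c_k$ is a cost. For every $U\subseteq V$, one can compute a list of at most $(2^qN)^{\bar c_k(U)+1}$ elements of $\X_U$ that contains $x_U$ for every $x$ belonging to cluster $k$. This takes $f(H)N^{\bar c_k(U)+1}\log N$ operations.
\end{prop}
\begin{proof}
Deferred to Section S1.
\end{proof}

\subsection{Cluster-specific graphs}

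The next result is the core of the paper. It assumes no submodularity, only (C1) and (C2).

\begin{prop}[Existence of a cheap cover]\label{prop:cover}
There is an absolute constant $A_0$ with the following property. For a hypergraph $H$, write $\phi=\phi(H)$, $a=\adw(H)$ and
\[
\omega(H)=A_0\min\big\{\phi\log(2\phi),\ a\sqrt{\log(2a)}\big\}.
\]
For every cost $c$ on $H$ there is a cover in which each clique is contained in a set $U$ with $\bar c(U)\le\omega(H)$.
\end{prop}
\begin{proof}
Deferred to Section S2.
\end{proof}

The cover depends on the cost, and hence on the cluster. The bound $\omega(H)$ is common to all clusters.

\section{Exact inference}\label{sec:inf}

The algorithm consists of three steps.
\begin{enumerate}
\item Compute the signature of every row, and enumerate the clusters.
\item For each cluster $k$, find by exhaustive search a cover $\G_k$ minimizing $\max_C\min_{U\supseteq C}\bar c_k(U)$, where $C$ ranges over its cliques.
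\item List the clique configurations by Proposition~\ref{prop:list}, compute $Z_k=\sum_x\prod_e\psi_e^{(k)}(x_e)$ on a junction tree of $\G_k$, and return $\sum_kZ_k$.
\end{enumerate}
No knowledge of the width is required.

\begin{prop}[Exact summation]\label{prop:sum}
Over every commutative semiring, the algorithm computes $Z$ in $f(H)N^{\omega(H)+1}\log N$ elementary and semiring operations. With $w=\subw(H)$, this is $f(H)N^{O(w\sqrt{\log2w})}$.

If the tables are nonnegative reals and $Z>0$, then, with $0/0=0$,
\[
p(x)=\sum_{k:\,Z_k>0}\frac{Z_k}{Z}\,p_k(x),\qquad
p_k(x)=\frac{\prod_{C\in\mathcal C_k}p_k(x_C)}{\prod_{S\in\mathcal S_k}p_k(x_S)}.
\]
Here $\mathcal C_k$ and $\mathcal S_k$ are the cliques and the separators of $\G_k$, the latter counted with multiplicity. The distributions $p_k$ have disjoint supports, and each clique marginal has at most $(2^qN)^{\omega(H)+1}$ nonzero entries.
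\end{prop}
\begin{proof}
Deferred to Section S1.
\end{proof}

\subsection{Summaries of the distribution}

Once the mixture is available, the usual junction tree computations apply cluster by cluster. The marginal of $p$ on a scope is the weighted sum of the corresponding marginals of the $p_k$. An exact draw from $p$ is obtained by choosing $k$ with probability $Z_k/Z$ and then sampling along the junction tree of $\G_k$. Conditioning on observed values only deletes rows, so it preserves the bound on the running time. The semiring $(\max,\times)$ gives the largest value of the product.

\section{Comparison of widths and lower bounds}\label{sec:comp}

\citet{Marx13} proved that $\subw=O(\adw^4)$. Proposition~\ref{prop:cover} makes this relation almost linear and extends it to the sharp submodular width.

\begin{prop}[Equivalence of widths]\label{prop:widths}
For every hypergraph $H$,
\[
\phi(H)/4\le\adw(H)\le\subw(H)\le\ssubw(H)\le\omega(H).
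\]
In particular, $\ssubw=O(\adw\sqrt{\log(2\adw)})$ and $\subw=O(\phi\log(2\phi))$.
\end{prop}
\begin{proof}
Deferred to Section S3.
\end{proof}

We use ETH in the following form: for some $\delta>0$, no algorithm decides in time $O(2^{\delta m})$ the satisfiability of formulas with $m$ clauses, each of at most three literals, in which every variable occurs in at most three clauses. This follows from the usual form by sparsification \citep{IPZ01} and the standard replacement of a variable by a cycle of copies. Below, $L$ is the length of the input.

\begin{prop}[Lower bound for a fixed hypergraph]\label{prop:lower}
Assume ETH. There are constants $\gamma>0$ and $w_0\ge2$ such that, for every fixed $H$ with $w=\subw(H)\ge w_0$, no algorithm decides whether $Z\ne0$ for $0$--$1$ tables on $H$ in time $O(L^{\gamma w/\log w})$.
\end{prop}
\begin{proof}
Deferred to Section S3.
\end{proof}

\begin{prop}[Dichotomy]\label{prop:dich}
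Let $\mathcal H$ be any class of hypergraphs. If $\mathcal H$ has bounded submodular width, then computing $Z$, and in particular counting solutions, is fixed-parameter tractable on $\mathcal H$. Otherwise, assuming ETH, no algorithm running in time $f(H)L^{o(w/\log w)}$, with $w=\subw(H)$, even decides on $\mathcal H$ whether $Z\neq0$.
\end{prop}
\begin{proof}
Deferred to Section S3.
\end{proof}

\section{Conclusion}\label{sec:conc}

We have shown that a product of sparse tables is an exact mixture of decomposable models with disjoint supports, whose clique tables have polynomial size whenever the submodular width is bounded. Under ETH, exact counting and decision are therefore fixed-parameter tractable on the same classes of hypergraphs. For every hypergraph of large width, the optimal exponent is determined up to a factor $O(\log^{3/2}w)$.

Some finer questions are not settled here. We do not show that counting is possible with exponent $w$, as decision is, or even with exponent $O(w)$. The logarithm in Proposition~\ref{prop:lower} is the one already present in the bound of \citet{Marx10} for graphs. Finally, our function $f$ is very large, and the algorithm is not meant for practical use as it stands.

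\section*{Supplementary Materials}

The proofs appear after the references. Section S1 treats the allocation and the algorithm, Section S2 constructs the covers, and Section S3 proves the results of Section~\ref{sec:comp}.

\begin{thebibliography}{99}\small

\bibitem[Abo Khamis et al.(2020)]{FAQAI}
Abo Khamis, M., Curtin, R. R., Moseley, B., Ngo, H. Q., Nguyen, X., Olteanu, D. \& Schleich, M. (2020). Functional aggregate queries with additive inequalities. \textit{ACM Transactions on Database Systems} 45.

\bibitem[Abo Khamis et al.(2016)]{ANR16}
Abo Khamis, M., Ngo, H. Q. \& Rudra, A. (2016). FAQ: questions asked frequently. In \textit{Proceedings of PODS}.

\bibitem[Abo Khamis et al.(2017)]{ANS17}
Abo Khamis, M., Ngo, H. Q. \& Suciu, D. (2017). What do Shannon-type inequalities, submodular width, and disjunctive Datalog have to do with one another? In \textit{Proceedings of PODS}.

\bibitem[Alon et al.(1997)]{AYZ97}
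Alon, N., Yuster, R. \& Zwick, U. (1997). Finding and counting given length cycles. \textit{Algorithmica} 17, 209--223.

\bibitem[Arora et al.(2009)]{ARV09}
Arora, S., Rao, S. \& Vazirani, U. (2009). Expander flows, geometric embeddings and graph partitioning. \textit{Journal of the ACM} 56.

\bibitem[Berkholz \& Vinall-Smeeth(2025)]{BV25}
Berkholz, C. \& Vinall-Smeeth, H. (2025). Factorised representations of join queries: tight bounds and a new dichotomy. Preprint.

\bibitem[Bressan et al.(2023)]{BLR23}
Bressan, M., Lanzinger, M. \& Roth, M. (2023). The complexity of pattern counting in directed graphs and the role of the outdegree. In \textit{Proceedings of STOC}.

\bibitem[Dalmau \& Jonsson(2004)]{DJ04}
Dalmau, V. \& Jonsson, P. (2004). The complexity of counting homomorphisms seen from the other side. \textit{Theoretical Computer Science} 329, 315--323.

\bibitem[Feige et al.(2008)]{FHL08}
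Feige, U., Hajiaghayi, M. \& Lee, J. R. (2008). Improved approximation algorithms for minimum weight vertex separators. \textit{SIAM Journal on Computing} 38, 629--657.

\bibitem[Ferrini \& Castelletti(2026)]{FC26}
Ferrini, L. \& Castelletti, F. (2026). Graphical model-based clustering of categorical data. arXiv:2601.14849.

\bibitem[Focke et al.(2022)]{FGRZ22}
Focke, J., Goldberg, L. A., Roth, M. \& \v{Z}ivn\'y, S. (2022). Approximately counting answers to conjunctive queries with disequalities and negations. In \textit{Proceedings of PODS}.

\bibitem[Grohe \& Marx(2014)]{GM14}
Grohe, M. \& Marx, D. (2014). Constraint solving via fractional edge covers. \textit{ACM Transactions on Algorithms} 11.

\bibitem[Impagliazzo et al.(2001)]{IPZ01}
Impagliazzo, R., Paturi, R. \& Zane, F. (2001). Which problems have strongly exponential complexity? \textit{Journal of Computer and System Sciences} 63, 512--530.

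\bibitem[Joglekar \& R\'e(2018)]{JR18}
Joglekar, M. \& R\'e, C. (2018). It's all a matter of degree: using degree information to optimize multiway joins. \textit{Theory of Computing Systems} 62, 810--853.

\bibitem[Lanzinger(2026)]{Lan26}
Lanzinger, M. (2026). Cuts and gauges for submodular width. Preprint.

\bibitem[Lauritzen(1996)]{Lau96}
Lauritzen, S. L. (1996). \textit{Graphical Models}. Oxford University Press.

\bibitem[Lauritzen \& Spiegelhalter(1988)]{LS88}
Lauritzen, S. L. \& Spiegelhalter, D. J. (1988). Local computations with probabilities on graphical structures and their application to expert systems. \textit{Journal of the Royal Statistical Society B} 50, 157--224.

\bibitem[Leighton \& Rao(1999)]{LR99}
Leighton, T. \& Rao, S. (1999). Multicommodity max-flow min-cut theorems and their use in designing approximation algorithms. \textit{Journal of the ACM} 46, 787--832.

\bibitem[Marx(2010)]{Marx10}
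Marx, D. (2010). Can you beat treewidth? \textit{Theory of Computing} 6, 85--112.

\bibitem[Marx(2011)]{Marx11}
Marx, D. (2011). Tractable structures for constraint satisfaction with truth tables. \textit{Theory of Computing Systems} 48, 444--464.

\bibitem[Marx(2013)]{Marx13}
Marx, D. (2013). Tractable hypergraph properties for constraint satisfaction and conjunctive queries. \textit{Journal of the ACM} 60.

\bibitem[Valiant(1982)]{Val82}
Valiant, L. G. (1982). A scheme for fast parallel communication. \textit{SIAM Journal on Computing} 11, 350--361.

\end{thebibliography}

\newpage
\begin{center}{\Large Supplementary Material}\end{center}

\section*{S1\quad Cluster allocation and exact inference}

\subsection*{Proof of Proposition \ref{prop:list}: marginal tables within a cluster}

Every set $S$ in \eqref{eq:cost} lies in $U\cap\nb(v)$. If $U'\cap\nb(v)\subseteq U$, each pair $(e,S)$ admissible for $U'$ is thus admissible for $U$. This gives (C1).

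For (C2), let $v_1,\dots,v_m\in e$, put $S_i=\{v_1,\dots,v_i\}$, and take any $r\in R_e^{(k)}$. Then
\[
q\sum_{i=1}^m c_k(v_i\g S_{i-1})\le\sum_{i=1}^m\log_b\frac{n^e_{r_{S_{i-1}}}}{n^e_{r_{S_i}}}\le\log_b|R_e|\le q .
\]

Now order $U$ optimally as $v_1,\dots,v_m$, and build the list one variable at a time. At step $i$, let $(e,S)$ attain the minimum in \eqref{eq:cost} for $v_i$ and $\{v_1,\dots,v_{i-1}\}$, and put $\sigma_i=\sigma_e^{(k)}(v_i,S)$. Extend each listed configuration $x$ by every level $x_{v_i}$ such that $(x_S,x_{v_i})$ is the restriction of a row of $R_e^{(k)}$. No configuration belonging to the cluster is lost.

Each such level satisfies $n^e_{(x_S,x_{v_i})}>b^{-\sigma_i-1}n^e_{x_S}$, and these counts add up to at most $n^e_{x_S}$. So there are at most $b^{\sigma_i+1}$ extensions. All the lists therefore have length at most
\[
b^{\sum_i(\sigma_i+1)}\le b^{q(\bar c_k(U)+1)}\le(2^qN)^{\bar c_k(U)+1}.
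\]
The extensions are found by binary search in sorted projections of the tables. Since $\bar c_k(U)\le q$, the power of $2^q$ can be absorbed in $f(H)$. \qed

\subsection*{Proof of Proposition \ref{prop:sum}: exact summation}

Step 1 takes $f(H)N\log N$ operations by sorting. Step 2 uses only $H$ and the signatures, and takes $f(H)$ operations. By Propositions \ref{prop:list} and \ref{prop:cover}, every clique $C$ of $\G_k$ receives a list of at most $(2^qN)^{\omega(H)+1}$ configurations, obtained by projecting the list of a suitable $U\supseteq C$.

Assign each scope to one clique containing it. Define the potential of $C$ to be the product of its assigned tables $\psi_e^{(k)}$ on its list, and zero off the list. If $x$ belongs to cluster $k$, all its clique restrictions are listed, so the product of the potentials is $\prod_e\psi_e^{(k)}(x_e)$. If not, both products vanish. Message passing on the junction tree sums this product, using only addition and multiplication, in $f(H)N^{\omega(H)+1}\log N$ operations. By \eqref{eq:mix}, $Z=\sum_kZ_k$. Moreover $\omega(H)\le A_0w\sqrt{\log2w}$, because $\adw\le\subw$.

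In the nonnegative case, put $p_k=Z_k^{-1}\prod_e\psi_e^{(k)}$. This distribution factorizes over the cliques of the decomposable graph $\G_k$, so it has the stated clique--separator form \citep{Lau96}. Its support is cluster $k$, and its clique marginals vanish off the lists. \qed

\section*{S2\quad Cluster-specific graphs}

Fix a cost $c$. For weights $s\ge0$ on the scopes, write
\[
|s|=\sum_{e}s(e),\qquad \ell(v)=\sum_{e\ni v}s(e).
\]
We use four elementary facts.

\begin{itemize}
\item[(F1)] Order any set $U$. Let $y(v)$ be the cost of $v\in U$ given its predecessors in $U$, and let $y=0$ off $U$. Then $y$ is a fractional independent set. Indeed, by (C1), dropping the predecessors outside a scope $e$ can only increase the costs, and then (C2) applies.

\item[(F2)] Every fractional independent set $y$ satisfies $\sum_v\ell(v)y(v)=\sum_es(e)y(e)\le|s|$.

\item[(F3)] We have $\bar c(\{v\})\le1$ and $\bar c(U\cup U')\le\bar c(U)+\bar c(U')$. The first bound is (C2). For the second, list $U$ in its optimal order, then $U'\setminus U$ in the optimal order of $U'$, and use (C1).

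\item[(F4)] Let $\nu$ be a probability on $V$. Every cover has a clique $S$ such that all components of $\G_H-S$ have $\nu$-mass at most $1/2$. Otherwise, let each clique point to the branch of the junction tree containing its heavy component. Two adjacent cliques would point at each other, giving two disjoint sets of mass above $1/2$.
\end{itemize}

\subsection*{Rounding along a line}

The following lemma is the separation argument of \citet[Section 5]{Marx13}, proved here for costs.

\begin{lem}\label{lem:line}
Let $s>0$ on all scopes, and let $D\subseteq V$. Let $g:D\to\mathbb R$ satisfy $|g(u)-g(v)|\le\ell(u)+\ell(v)$ for adjacent $u,v\in D$. Suppose that $g\le0$ on $A\subseteq D$ and $g\ge\Delta>0$ on $B\subseteq D$. Then some $T\subseteq D$ with $\bar c(T)\le48|s|/\Delta$ meets every path from $A$ to $B$ inside $D$.
\end{lem}

\begin{proof}
For $t\in(0,\Delta)$, let $T_0(t)=\{v\in D:|g(v)-t|\le\ell(v)\}$. A path from $A$ to $B$ has consecutive vertices with $g(u)<t\le g(v)$. Since $(t-g(u))+(g(v)-t)\le\ell(u)+\ell(v)$, one of them is in $T_0(t)$.

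Let $\lambda(v)$ be the integer power of $2$ with $\ell(v)\le\lambda(v)<2\ell(v)$. Define the \emph{block} of $v$ as $\lfloor g(v)/(2\lambda(v))\rfloor$. Order $D$ by decreasing $\lambda$. Among vertices with equal $\lambda$, put those in even blocks first, and break remaining ties arbitrarily. Call a path \emph{increasing} if it follows this order. Let $T(t)\supseteq T_0(t)$ be the set of vertices from which an increasing path in $D$ reaches $T_0(t)$. We claim that
\begin{equation}\label{eq:near}
v\in T(t)\quad\Longrightarrow\quad|g(v)-t|\le24\,\ell(v).
\end{equation}

To see this, split an increasing path from $v$ to $T_0(t)$ into maximal segments on which $\lambda$ is constant. Within a segment of value $\lambda$, consecutive vertices have blocks that differ by at most one. The parity of the block changes at most once. So the segment stays within two consecutive blocks, and $g$ varies along it by less than $4\lambda$. The step to the next segment changes $g$ by at most $2\lambda$. For the last segment, the distance from its final value of $g$ to $t$ is also at most $2\lambda$. The values of $\lambda$ on the segments are distinct powers of $2$ not exceeding $\lambda(v)$. Hence $|g(v)-t|\le6\cdot2\lambda(v)\le24\ell(v)$, which proves \eqref{eq:near}.

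Let $y$ be the fractional independent set that (F1) gives for this ordering of $D$. The set $T(t)$ contains all earlier neighbours in $D$ of each of its members. By (C1), the induced ordering gives $\bar c(T(t))\le y(T(t))$. Now \eqref{eq:near} and (F2) yield
\[
\int_0^\Delta\bar c(T(t))\,dt\le48\sum_v\ell(v)y(v)\le48|s|,
\]
so $T=T(t)$ works for some $t$.
\end{proof}

\subsection*{Weights on the scopes}

Let $d_s(u,v)$ be the minimum, over paths from $u$ to $v$, of the total weight of the scopes that meet the path. It is $\infty$ if there is no such path.

\begin{lem}\label{lem:dual}
Let $\nu$ be a probability on $V$.
\begin{itemize}
\item[(i)] There is $s\ge0$ with $|s|\le\phi$ and $\sum_{u,v}\nu(u)\nu(v)\min\{1,d_s(u,v)\}\ge1/16$.
\item[(ii)] There are $s\ge0$ with $|s|\le a$ and a random set $S\subseteq V$ such that $\Pr(v\in S)\le\ell(v)$ for all $v$, and every component of $\G_H-S$ always has $\nu$-mass at most $1/2$.
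\end{itemize}
\end{lem}

\begin{proof}
(i) A \emph{partial routing} assigns to each ordered pair $(u,v)$ a subprobability on the paths from $u$ to $v$, of total mass $\pi(u,v)$. Draw a pair from $\nu\otimes\nu$. Let $\epsilon$ be the probability that it receives no path. Let $\kappa_e$ be the probability that it receives a path meeting $e$, and put $\kappa=\max_e\kappa_e$. The minimax theorem, applied to $\epsilon+\sum_es(e)\kappa_e$, gives
\[
\min_{\text{routings}}(\epsilon+\phi\kappa)=\max_{s\ge0,\,|s|\le\phi}\ \sum_{u,v}\nu(u)\nu(v)\min\{1,d_s(u,v)\}.
\]
Suppose that this value is below $1/16$, and take an optimal routing. By Markov's inequality, the set $U=\{u:\sum_z\nu(z)\pi(u,z)\ge3/4\}$ has $\nu(U)\ge1-4\epsilon\ge3/4$. For $u,u'\in U$,
\[
\sum_z\nu(z)\pi(u,z)\pi(u',z)\ge\sum_z\nu(z)\{\pi(u,z)+\pi(u',z)-1\}\ge\tfrac12 .
\]
We now route through a random intermediate vertex, as in \citet{Val82}. Draw $u,u'$ independently from $\nu(\cdot\g U)$. Draw $z$ with probability proportional to $\nu(z)\pi(u,z)\pi(u',z)$. Then draw paths from $u$ to $z$ and from $u'$ to $z$ according to the normalized routing. Each of the two meets a given scope with probability at most $\frac43\cdot2\kappa$. Their union contains a path from $u$ to $u'$, which meets any given scope with probability at most $16\kappa/3<1/\phi$. This contradicts \eqref{eq:phi}.

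(ii) Call $S$ \emph{balanced} if all components of $\G_H-S$ have mass at most $1/2$. By (F4) and the definition of $a$, for every fractional independent set $y$ there is a balanced $S$ with $y(S)\le a$. By the minimax theorem, there is a random balanced $S$ with $\sum_v\Pr(v\in S)y(v)\le a$ for all such $y$. The dual of the linear program maximizing this sum over $y$ provides $s$.
\end{proof}

\subsection*{Balanced separators}

We use Theorem 1 of \citet{ARV09} in the following form. For every $\theta>0$ there is $\rho>0$ with this property. Suppose that $m\ge2$ unit vectors in a Euclidean space, with repetitions allowed, have squared distances that satisfy the triangle inequality and average at least $\theta$. Then there are two subfamilies, each of size at least $\rho m$, such that every vector of one is at squared distance at least $\rho/\sqrt{\log m}$ from every vector of the other.

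\begin{lem}\label{lem:sep}
There are absolute constants $\beta\in(0,1)$ and $A_1$ such that, for every probability $\nu$ on $V$, some $S\subseteq V$ satisfies
\[
\bar c(S)\le A_1\min\big\{\phi\log(2\phi),\ a\sqrt{\log(2a)}\big\}
\]
and leaves only components of $\nu$-mass at most $1-\beta$ in $\G_H-S$.
\end{lem}

\begin{proof}
We prove the two bounds in parallel.
\begin{itemize}
\item In case (i), take $s$ from Lemma \ref{lem:dual}(i), and set $\tau=2^{-11}$.
\item In case (ii), take $s$ from Lemma \ref{lem:dual}(ii), and set $\tau=\epsilon_0/\sqrt{\log(2a)}$. The absolute constant $\epsilon_0\le2^{-11}$ is fixed in Step 4.
\end{itemize}
Increase $s$ slightly so that it is positive on all scopes, keeping $|s|\le2\phi$ or $|s|\le2a$ respectively. The other conclusions of Lemma \ref{lem:dual} remain valid.

\medskip\noindent\emph{Step 1: removing long vertices.}
Let $S_0=\{v:\ell(v)>\tau\}$. Applying (F1) and (F2) to any ordering of $S_0$ gives $\bar c(S_0)\le|s|/\tau$, which is within the required bound. If all components of $\G_H-S_0$ have mass at most $0.99$, we are done. Otherwise, let $D$ be the component of larger mass, and put $\nu_D=\nu(\cdot\g D)$. Give each edge $uv$ inside $D$ the length $\ell(u)+\ell(v)\le2\tau$. Let $d$ be the resulting shortest path metric on $D$.

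\medskip\noindent\emph{Step 2: covering $D$ by few cells.}
Choose a maximal set of centres in $D$ at mutual distances above $8\tau$. Suppose that there are at least two. From each centre, follow a shortest path towards another centre, and stop when the length first reaches $\tau$. The resulting path $P$ has length less than $3\tau$. It is induced, since $\ell>0$. Therefore
\[
\tau\le2\sum_{v\in P}\ell(v)\le4\sum_{e:\,e\cap P\ne\emptyset}s(e).
\]
No scope meets the paths of two different centres, because those centres would then be within $3\tau+2\tau+3\tau$ of each other. So there are at most $4|s|/\tau$ centres. In all cases, assigning each point to a nearest centre partitions $D$ into $n\le1+4|s|/\tau$ cells of diameter at most $16\tau$.

In the next two steps we find $A,B\subseteq D$ whose $\nu_D$-masses are bounded below by an absolute constant and which satisfy $d(A,B)\ge\Delta$. Here $1/\Delta=O(\log(2\phi))$ in case (i), and $1/\Delta=O(\sqrt{\log(2a)})$ in case (ii).

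\medskip\noindent\emph{Step 3: two distant sets in case (i).}
On $D$ we have $d_s\le d+\tau$, where the term $\tau$ accounts for equal endpoints. So the mean of $\min\{1,d\}$ under $\nu_D\otimes\nu_D$ is at least $1/16-0.02-\tau\ge\theta$, with $\theta=1/32$. If a set of diameter at most $\theta/2$ has $\nu_D$-mass $\mu$, then $\theta\le\theta/2+1-\mu^2$. Thus $\mu\le1-4\eta$, where $\eta=\theta/16$.

Let $J$ be the least integer with $(1+\eta)^J>n/\eta$, so that $J=O(\log(2\phi))$. Put $\Delta=\theta/(8J)$. Start with $R=D$, and repeat the following while $\nu_D(R)>\eta$.

Pick a cell whose intersection with $R$ has mass at least $\eta/n$. Let $Q_j$ be the set of points of $R$ within distance $j\Delta$ of that cell. By the choice of $J$, some $j<J$ satisfies $\nu_D(Q_{j+1})\le(1+\eta)\nu_D(Q_j)$. Retain $Q_j$, and delete $Q_{j+1}$ from $R$.

The retained sets are at mutual distances at least $\Delta$, and their total mass is at least $1-2\eta$. Each has diameter at most $16\tau+\theta/4=\theta/2$, and hence mass at most $1-4\eta$. If one of them has mass at least $\eta$, let $A$ be that set. Otherwise, let $A$ be a union of retained sets with mass in $[\eta,2\eta)$. In both situations, the union $B$ of the other retained sets has mass at least $\eta$.

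\medskip\noindent\emph{Step 4: two distant sets in case (ii).}
Draw the random set $S$ of Lemma \ref{lem:dual}(ii). Give the components of $\G_H-S$ independent uniform signs, and give the vertices of $S$ the sign $+1$. Let $F(v)$ be the sign of $v$, and put $\xi(u,v)=\Pr\{F(u)\ne F(v)\}$. The $F(v)$ are unit vectors in the $L^2$ space of this finite experiment. Their squared distances are $4\xi$, which satisfies the triangle inequality. Adjacent vertices outside $S$ have equal signs. So $\xi(u,v)\le\ell(u)+\ell(v)$ for adjacent $u,v$, and therefore $\xi\le d$ on $D$.

Draw $u,v$ independently from $\nu_D$. They lie in a common component of $\G_H-S$ with probability at most $0.5/0.99<0.51$. Also $u\in S$ with probability at most $\tau$. Outside these two events, their signs differ with probability $1/2$. The mean of $\xi$ is thus at least $(0.49-\tau)/2\ge0.24$.

Form a family containing $\lfloor100n\,\nu_D(Q)\rfloor$ copies of the centre of each cell $Q$. Its size $m$ lies between $99n$ and $100n$. Replacing points by their centres changes $\xi$ by at most $32\tau$. The rounding discards mass at most $0.01$ in each coordinate. So the average of $\xi$ over the family is at least $0.24-32\tau-0.02\ge0.2$.

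The theorem quoted above now gives an absolute $\rho>0$ and two subfamilies of size at least $\rho m$, between which $\xi\ge\rho/(4\sqrt{\log m})$. Let $A$ and $B$ be the unions of the cells represented in these subfamilies. Each has $\nu_D$-mass at least $0.99\rho$, and
\[
d(A,B)\ge\frac{\rho}{4\sqrt{\log m}}-32\tau .
\]
Since $m\le900a/\tau$, we have $\log m\le\{12+\log(1/\epsilon_0)\}\log(2a)$. Choose $\epsilon_0$ so small that $256\,\epsilon_0\sqrt{12+\log(1/\epsilon_0)}\le\rho$. Then $d(A,B)\ge32\tau$, and we take $\Delta=32\tau$.

\medskip\noindent\emph{Step 5: rounding.}
Apply Lemma \ref{lem:line} on $D$ with $g(v)=d(v,A)$, and let $T$ be the resulting set. By (F3),
\[
\bar c(S_0\cup T)\le|s|/\tau+48|s|/\Delta,
\]
which has the required order in each case. A component of $\G_H-(S_0\cup T)$ outside $D$ has mass below $0.01$. A component inside $D$ is disjoint from $A$ or from $B$. This proves the lemma.
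\end{proof}

\subsection*{Proof of Proposition \ref{prop:cover}: existence of a cheap cover}

Let $\Lambda$ be the bound on $\bar c(S)$ in Lemma \ref{lem:sep}, and put $M=(\Lambda+1)/\beta$. For $D\subseteq V$, let $\partial D$ be the set of vertices outside $D$ that have a neighbour in $D$. We prove the following statement by induction on $|D|$.

\begin{quote}
If $D$ and $W$ are disjoint, $\partial D\subseteq W$ and $\bar c(W)\le M$, then the graph induced on $D\cup\partial D$ has a tree decomposition in which some bag contains $\partial D$, and every bag lies in a set $U$ with $\bar c(U)\le M+\Lambda+1$.
\end{quote}

The case $D=V$, $W=\emptyset$ gives the proposition, since $M+\Lambda+1$ is at most an absolute multiple of $\min\{\phi\log(2\phi),a\sqrt{\log(2a)}\}$.

The statement is trivial for empty $D$, so let $D$ be nonempty. Order $W$ optimally, and let $y$ be the weights given by (F1). Then $y(V)=\bar c(W)\le M$. Apply Lemma \ref{lem:sep} to $\nu=y/y(V)$, or to any $\nu$ if $y=0$. Add one vertex of $D$ to the resulting set. We obtain a set $S$ that meets $D$, has $\bar c(S)\le\Lambda+1$, and satisfies $y(F)\le(1-\beta)M$ for every component $F$ of $\G_H-S$.

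Take $\partial D\cup(S\cap D)$ as the root bag. It lies in $W\cup S$, and $\bar c(W\cup S)\le M+\Lambda+1$ by (F3).

Let $D'$ be a component of the graph induced on $D\setminus S$. Let $F$ be the component of $\G_H-S$ containing $D'$, and put $W'=S\cup(W\cap F)$. Then $W'$ is disjoint from $D'$ and contains $\partial D'$.

Order $W'$ by listing $S$ first, in its optimal order, and then $W\cap F$ in the order of $W$. All neighbours of a vertex $v\in W\cap F$ lie in $F\cup S$. So every neighbour that preceded $v$ in $W$ still precedes it. By (C1), the cost of $v$ in the new order is at most $y(v)$. Hence
\[
\bar c(W')\le\bar c(S)+y(F)\le\Lambda+1+(1-\beta)M=M .
\]
Since $|D'|<|D|$, the induction hypothesis applies to $(D',W')$. The set $\partial D'$ is contained in the root bag. For each $D'$, attach its decomposition to the root through a bag containing $\partial D'$.

An edge with an endpoint in some $D'$ is covered by the decomposition for that $D'$, and every other edge lies in the root bag. A vertex of $D'$ occurs only in the decomposition for $D'$. A vertex of the root bag occurs in that decomposition only if it is in $\partial D'$, and then it is in the attached bag. The result is therefore a tree decomposition with the required properties. \qed

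\section*{S3\quad Comparison of widths and lower bounds}

\subsection*{Proof of Proposition \ref{prop:widths}: equivalence of widths}

Let $P$ attain the minimum in \eqref{eq:phi}, and let $\nu$ be the law of its endpoints. By taking shortcuts, we may assume that $P$ is induced. Then $y(v)=\frac\phi2\Pr(v\in P)$ is a fractional independent set, because $|P\cap e|\le2$ for every scope $e$.

In any cover, choose a clique $S$ as in (F4). If $P$ avoids $S$, its two independent endpoints lie in one component of $\G_H-S$. This has probability at most $1/2$. So $y(S)\ge\phi/4$, which proves $\adw\ge\phi/4$.

The two middle inequalities hold by definition. For the last one, let $h$ be any function allowed in the definition of $\ssubw$, and put
\[
c(v\g U)=\min_{e\ni v}\big\{h((U\cap e)\cup\{v\})-h(U\cap e)\big\}.
\]
Submodularity on the subsets of each scope gives (C1). Property (C2) follows by telescoping, since $h(e)\le1$. The sets $U$ and $(U\cap e)\cup\{v\}$ intersect inside $e$, so $h(U\cup\{v\})-h(U)\le c(v\g U)$. Summing along an optimal ordering gives $h(U)\le\bar c(U)$. Since $h$ is nondecreasing, the cover of Proposition \ref{prop:cover} has $h(C)\le\omega(H)$ on every clique $C$. \qed

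\subsection*{Proof of Proposition \ref{prop:lower}: lower bound for a fixed hypergraph}

Fix $H$, and let $\delta$ be the constant in ETH. Choose a random path as in \eqref{eq:phi} that meets each scope with probability at most $2/\phi$. We can take its endpoint law $\nu$ and its conditional laws given the endpoints to be rational. Implied constants below may depend on $H$.

\medskip\noindent\emph{Routing the formula.}
Take a formula with $m$ clauses, as in Section \ref{sec:comp}. Give every Boolean variable and every clause an independent \emph{terminal} drawn from $\nu$. For each occurrence of a variable in a clause, join their terminals by a path drawn from the conditional law. We implement this with an independent seed for each occurrence, which specifies one path for every pair of terminals.

Let $Y_e$ be the number of these paths that meet $e$. Then $\mathbb EY_e\le6m/\phi$. Each path depends on three of the independent choices, and each choice affects at most three paths. Hence
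\[
\mathbb E\sum_e(Y_e-\mathbb EY_e)^2=O(m).
\]
After expansion, this is the expectation of $O(m^2)$ terms, each depending on a bounded number of finite-valued choices. The method of conditional expectations thus finds, in deterministic polynomial time, terminals and paths with $Y_e\le6m/\phi+O(\sqrt m)$ for all $e$.

\medskip\noindent\emph{Constructing the tables.}
Let $B_v$ be the set of Boolean variables having a path through $v$, and let $\X_v=\{0,1\}^{B_v}$. Put $B_e=\bigcup_{v\in e}B_v$, so that $|B_e|\le Y_e$. A clause with terminal $v$ has all its variables in $B_v$. For each assignment of $B_e$ that satisfies all clauses with terminal in $e$, put the tuple of its restrictions to the sets $B_v$, $v\in e$, into $R_e$. Let $\psi_e$ be the indicator of $R_e$.

A satisfying assignment of the formula gives a configuration with $x_e\in R_e$ for all $e$. Conversely, take such a configuration. The vertices that store a given Boolean variable form a connected set, because all paths of that variable start at its terminal. Adjacent vertices share a scope, and therefore store the same value. This defines an assignment. It satisfies every clause, since every terminal lies in some scope. So $Z\ne0$ exactly when the formula is satisfiable.

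\medskip\noindent\emph{Running time.}
For large $m$, both the length $L$ of the instance and the time needed to construct it are at most $2^{7m/\phi}$. If $\phi\ge7/\delta$, an algorithm running in time $O(L^{\delta\phi/8})$ would decide the formula in time $O(2^{\delta m})$, contrary to ETH.

Finally, Proposition \ref{prop:widths} gives $\phi\le4w$ and $w\le A_0\phi\log(2\phi)$. Hence $\phi\ge w/\{A_0\log(8w)\}$, and the claim follows for suitable $\gamma$ and $w_0$. \qed

\subsection*{Proof of Proposition \ref{prop:dich}: dichotomy}

The first assertion follows from Proposition \ref{prop:sum}. When counting solutions, all integers involved have $f(H)\log N$ bits, so the bound on the bit complexity has the same form.

For the second, suppose that such an algorithm exists. Since the width is unbounded on $\mathcal H$, we can fix $H\in\mathcal H$ with $w\ge w_0$ for which the exponent of the algorithm is below $\gamma w/\log w$. For this $H$ the factor $f(H)$ is a constant, which contradicts Proposition \ref{prop:lower}. \qed

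\end{document}
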